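# Analytic and nonanalytic periodic solutions of differential equations with state-dependent delay

Claude

*Autonomous unpublished manuscript*

**Abstract.** We ask whether periodic solutions of analytic autonomous equations with state-dependent delay must be analytic. For a class of systems with rational data, we first show that analyticity forces the lag map to be analytically conjugate to a rotation. The proof uses a holomorphic extension of the solution on which the delayed argument can always be evaluated. For the model equation $\varepsilon u'(t)=-u(t)-ku(t-1-u(t))$, we then show that this rotation must be irrational. It follows that, for every $k>1$, the solutions on the first Hopf branch are nonanalytic for an open and dense set of small amplitudes, and uncountably many of them are smooth but nowhere analytic. Lastly, we construct analytic periodic solutions of the model equation.

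## 1. Introduction

Delays that depend on the state of a system arise in population dynamics, control, machining and electrodynamics; the survey [7] describes such models and their theory. When the delay is constant and the right-hand side is analytic, periodic solutions are analytic by a theorem of Nussbaum [19]. Whether this survives for state-dependent delay is a basic regularity question. It also matters for computations, since geometric decay of the Fourier coefficients is equivalent to analyticity. For collocation methods and computer-assisted proofs concerning such periodic solutions, see [1, 4].

We study the question for systems of the form
$$
u'(t)=f(u(t))+B(u(t))\,u\big(t-\tau(u(t))\big),\tag{1.1}
$$
and in more detail for the scalar equation
$$
u'(t)+au(t)=-b\,u\big(t-1-u(t)\big),\qquad a,b\in\mathbb R\setminus\{0\}.\tag{1.2}
$$
With $a=1/\varepsilon>0$, $b=k/\varepsilon$ and $k>1$, this is the standard model studied by Mallet-Paret and Nussbaum [15].

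Positive results are known under structural conditions. Krisztin [13] treated threshold delays. He and de la Llave [9] constructed analytic quasi-periodic solutions by conjugating the delayed argument to a rotation. An analyticity statement for delays governed by an additional differential equation appears in [10]; by Theorem 6.1 below, no such statement can cover all small periodic solutions of (1.2).

The closest earlier work is that of Mallet-Paret and Nussbaum [16, 17] on *prescribed* time-dependent delays. They discovered that regularity is governed by the dynamics of the lag map $t\mapsto t-\tau(t)$. Solutions are analytic at its attracting periodic points, whereas analyticity fails at a repelling one if a certain limit formed from the Taylor coefficients is nonzero. Periodic examples of this kind can be made autonomous by appending an oscillator, but the delay then remains prescribed. In (1.2), both the lag map and this limit depend on the unknown solution. To our knowledge, the question has remained open even for this equation.

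Our construction resembles the approach of Huang, Ostermann and Zhong [11] to time stepping with state-dependent delay. Their delayed argument leaves the mesh, so they extend the discrete solution to a set on which it can always be evaluated. We meet the same obstacle in complex time, where the delayed argument leaves the strip of analyticity. We therefore extend the solution to a Riemann surface that the lag map sends into itself. This surface turns out to be so rigid that no Taylor coefficients have to be examined. From [11] we take the fixed point formulation and the splitting of the delayed term used in Section 5. The remaining tools come from complex dynamics and valuation theory and are credited where they occur.

The paper is organized as follows. Section 2 fixes the assumptions and recalls facts on circle maps. In Section 3 we construct the extension and prove that the lag map of an analytic periodic solution of (1.1) is analytically conjugate to a rotation. Section 4 excludes rational rotations for (1.2), and Section 5 locates the points at which analyticity fails. In Section 6 we show that (1.2) has periodic solutions of three kinds: analytic ones, ones with a finite nonzero number of singular points per period, and nowhere analytic ones.

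## 2. Analytical framework

Throughout the paper we work under the following assumption.

**Assumption 2.1.** The function $u\in C^1(\mathbb R;\mathbb R^d)$ is a nonconstant solution of (1.1) with period $T>0$. The function $\tau$ and the entries of the vector $f$ and the matrix $B$ are real rational functions. Their denominators and $\det B$ have no zeros on $u(\mathbb R)$.

Every nonconstant periodic solution of (1.2) satisfies this assumption. By induction, $u\in C^\infty$. We define the *lag map* and the *singular set* by
$$
\eta(t)=t-\tau(u(t)),\qquad \mathcal N=\{t\in\mathbb R: u\text{ is not analytic in any neighborhood of }t\}.
$$
The set $\mathcal N$ is closed and $T$-periodic, and $\eta(t+T)=\eta(t)+T$. We write $\eta^n$ for the $n$th iterate.

If $\eta$ is a diffeomorphism, it has a rotation number
$$
\rho=\lim_{n\to\infty}\frac{t-\eta^n(t)}{nT},
$$
which does not depend on $t$. Its relevance for prescribed delays was pointed out in [20]. We use the following facts from [12, Chapters 11 and 12].

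- **(R1)** The rotation number depends continuously on the map in the uniform topology. If $\eta_1<\eta_2$ everywhere and one of the two rotation numbers is irrational, then they differ.
- **(R2)** If $\rho=m/q$ in lowest terms, the equation $\eta^q(t)=t-mT$ has solutions, called *periodic points*. For every $t$, the sequence $\eta^{nq}(t)+nmT$ converges to one of them.
- **(R3)** If $\eta\in C^2$ and $\rho$ is irrational, every orbit is dense modulo $T$ (Denjoy's theorem).

A periodic point $t$ is *attracting* if $(\eta^q)'(t)<1$, *repelling* if $(\eta^q)'(t)>1$, and *hyperbolic* in either case.

The next lemma shows that these notions apply to (1.2). For prescribed delays, its second assertion goes back to [16].

**Lemma 2.1.** *For a nonconstant periodic solution of (1.2), we have $\eta'>0$. Moreover, $t\in\mathcal N$ if and only if $\eta(t)\in\mathcal N$.*

*Proof.* The function $y=\eta'=1-u'=1+au+b\,u\circ\eta$ satisfies
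$$
y'=a(1-y)+by\,(1-y\circ\eta).\tag{2.1}
$$
At every zero of $y$ we have $y'=a\neq0$. A periodic function cannot cross zero in one direction only, so $y$ has no zeros. Its mean value is $1$, and hence $y>0$.

If $u$ is analytic near $\eta(t_0)$, then near $t_0$ it solves the analytic ordinary differential equation $w'=-aw-bu(t-1-w)$, and so it is analytic there. Conversely, if $u$ is analytic near $t_0$, then so are $\eta$ and $u\circ\eta=-(u'+au)/b$. Since $\eta'(t_0)>0$, the function $u$ is analytic near $\eta(t_0)$. ∎

## 3. Holomorphic extension of the solution

In this section we suppose that $u$ is analytic and construct an extension that is closed under the lag map. Let $\widehat{\mathbb C}$ denote the Riemann sphere, and put $M=\widehat{\mathbb C}^{2d}$. Riemann surfaces are understood to be connected. The following lemma is Weyl's construction of the analytic configuration [22], written for $2d$ functions instead of two.

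**Lemma 3.1.** *There are a disjoint union $\mathcal S$ of Riemann surfaces and a holomorphic map $\Phi:\mathcal S\to M$ with the following property. Every nonconstant holomorphic map $\Psi$ from a Riemann surface $Y$ to $M$ has exactly one holomorphic lift $g:Y\to\mathcal S$ with $\Phi\circ g=\Psi$.*

*Proof.* Let $\mathcal S$ be the set of irreducible germs of analytic curves in $M$, and let $\Phi$ assign to a germ its base point. The image of a nonconstant holomorphic germ $(\mathbb C,0)\to M$ is such a germ. Each element of $\mathcal S$ has an injective holomorphic parametrization $\pi$ by a disc [6, §6].

The maps sending $\zeta$ to the image germ of $\pi$ at $\zeta$ serve as charts. Transition maps are continuous and holomorphic off isolated points, hence holomorphic. Distinct irreducible germs with the same base point meet only at that point, so $\mathcal S$ is Hausdorff.

Given $\Psi$, let $g(y)$ be its image germ at $y$. In a chart, $g=\pi^{-1}\circ\Psi$, which is holomorphic by the removable singularity theorem. Any other lift is an open map and must therefore also send $y$ to this germ. ∎

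The function $u$ extends holomorphically to a strip $\Sigma$ around $\mathbb R$. Let $\gamma:\Sigma\to\mathcal S$ be the lift of $(u,u')$, and let $S$ be the component containing $\gamma(\Sigma)$. Uniqueness of the lift gives $\gamma(t+T)=\gamma(t)$.

We write $\Phi|_S=(U,W)$, where $U$ and $W$ are vectors of meromorphic functions. After relabeling, the component $u_1$ is nonconstant. The meromorphic differential $\omega=\mathrm dU_1/W_1$ then satisfies
$$
\gamma^*\omega=\mathrm dt.
$$
If $\gamma$ has local degree $l$ at $t$ and $\omega$ has order $n$ at $\gamma(t)$, this identity gives $l(n+1)=1$. Hence $\gamma$ is an immersion and avoids the poles of $\omega$.

We now solve (1.1) for the delayed value and set, on $S$,
$$
\widetilde U=B(U)^{-1}\big(W-f(U)\big),\qquad
\widetilde\omega=\omega-\mathrm d\big(\tau(U)\big),\qquad
\widetilde W=\frac{\mathrm d\widetilde U}{\widetilde\omega}.\tag{3.1}
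$$
These objects are meromorphic, by Assumption 2.1 and because $\gamma^*\widetilde\omega=\mathrm d\eta\not\equiv0$. On a thinner strip, which $\eta$ maps holomorphically into $\Sigma$, equation (1.1) yields
$$
(\widetilde U,\widetilde W)\circ\gamma=(u,u')\circ\eta=\Phi\circ\gamma\circ\eta .
$$
Let $F:S\to\mathcal S$ be the lift of $(\widetilde U,\widetilde W)$. By uniqueness, $F\circ\gamma=\gamma\circ\eta$. Thus $F$ is a nonconstant holomorphic map of $S$ into itself, and
$$
F\circ\gamma=\gamma\circ\eta,\qquad \Phi\circ F=(\widetilde U,\widetilde W),\qquad F^*\omega=\omega-\mathrm d\big(\tau(U)\big).\tag{3.2}
$$

The next two lemmas restrict $F$ when $S$ is not hyperbolic. Let $\mathsf T(r,g)$ be the Nevanlinna characteristic of a nonconstant meromorphic function $g$ on $\mathbb C$, and let $N(r,c,g)$ be the counting function of its $c$-points. We recall three facts from [8, Chapters 1 and 2].

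- **(N1)** We have $N(r,c,g)\le\mathsf T(r,g)+O(1)$. The characteristic of a rational expression in several functions is at most a constant times the sum of their characteristics, plus $O(1)$.
- **(N2)** For each $\kappa>1$, we have $\mathsf T(r,g')\le C\,\mathsf T(\kappa r,g)$ for all large $r$.
- **(N3)** If $g$ is entire and $c_1,\dots,c_K\in\mathbb C$ are distinct, then $(K-1-o(1))\mathsf T(r,g)\le\sum_iN(r,c_i,g)$ as $r\to\infty$ outside a set of finite measure.

**Lemma 3.2.** *If $S$ has a universal covering $\pi:\mathbb C\to S$, then every lift $\widehat F:\mathbb C\to\mathbb C$ of $F$ is a polynomial.*

*Proof.* Suppose that $\widehat F$ is transcendental. By Baker's theorem [3], it has a periodic point, of some period $q$, whose multiplier satisfies $|\mu|>1$. The associated Poincaré function [18, §8] is a nonconstant entire function $L$ with
$$
L(\mu z)=\widehat F^q(L(z)).\tag{3.3}
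$$

Put $\Psi_j=\Phi\circ F^j\circ\pi\circ L$, and let $\mathsf T_j(r)$ be the sum of the characteristics of its components. By (3.1) and (3.2), the components of $\Psi_{j+1}$ are rational expressions in those of $\Psi_j$ and $\Psi_j'$. Choose $\kappa>1$ with $\kappa^q<|\mu|$. From (N1) and (N2) we get $\mathsf T_{j+1}(r)\le C\,\mathsf T_j(\kappa r)$ for large $r$. Since $\Psi_q(z)=\Psi_0(\mu z)$, it follows that
$$
\mathsf T_0(|\mu|r)\le C\,\mathsf T_0(\kappa^qr)
$$
for large $r$. Iterating this inequality shows that $\mathsf T_0$ grows at most polynomially.

Every $c$-point of $L$ is a $U_1(\pi(c))$-point of the nonconstant function $U_1\circ\pi\circ L$, with at least the same multiplicity. Therefore $N(r,c,L)\le\mathsf T_0(r)+O(1)$. By (N3) with $K=2$, the function $L$ has finite order.

On the other hand, $\widehat F^q$ takes some value $c$ infinitely often. Apply (N3) to $L$ and $K$ preimages of $c$. By (3.3), the sum of their counting functions is at most $\mathsf T(|\mu|r,L)+O(1)$. For large $r$, the interval $[r,2r]$ contains a nonexceptional radius, and so
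$$
(K-2)\,\mathsf T(r,L)\le\mathsf T(2|\mu|r,L).
$$
The order of $L$ is thus at least $\log(K-2)/\log(2|\mu|)$ for every $K\geq3$, which is a contradiction. ∎

**Lemma 3.3.** *Let $S=\widehat{\mathbb C}$, or let $S=\mathbb C$ and $F$ be a polynomial. Then $F$ has degree one. The set $P$ of points at which $\omega$ has a nonzero residue is nonempty and satisfies $F^{-1}(P)=P$.*

*Proof.* The integral of $\omega$ over the closed curve $\gamma|_{[0,T]}$ equals $T$, so $P\neq\emptyset$. Exact differentials have no residues. If $l_z$ is the local degree of $F$ at $z$, then (3.2) gives
$$
\operatorname{Res}_z\omega=l_z\operatorname{Res}_{F(z)}\omega .
$$
In particular, $F^{-1}(P)=P$.

Suppose that $\deg F\ge2$, and let $O=\bigcup_{n\ge0}F^{-n}(z_0)$ for some $z_0\in P$. This set is relatively compact in $S$, since backward orbits of a nonlinear polynomial are bounded. It consists of poles of $\omega$ and is therefore finite. From $F^{-1}(O)\subset O$ we obtain
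$$
\sum_{z\in O}|\operatorname{Res}_z\omega|\ge\sum_{z\in F^{-1}(O)}|\operatorname{Res}_z\omega|=\deg F\sum_{z\in O}|\operatorname{Res}_z\omega|,
$$
which is impossible. ∎

We can now prove the rigidity result.

**Theorem 3.1.** *Let Assumption 2.1 hold and let $u$ be analytic on $\mathbb R$. Then there are an analytic diffeomorphism $H$ of $\mathbb R$ and a number $\rho$ such that*
$$
H(t+T)=H(t)+1,\qquad H(\eta(t))=H(t)-\rho .\tag{3.4}
$$

*Proof.* We distinguish the three cases of the uniformization theorem.

If $S$ is hyperbolic, then $F$ does not expand its Poincaré metric, by the Schwarz–Pick lemma.

If $S$ is covered by $\mathbb C$, then $\widehat F$ is a polynomial by Lemma 3.2. For $S=\mathbb C$, it is affine by Lemma 3.3. For a cylinder or a torus, $\widehat F'$ is periodic, so $\widehat F$ is again affine. Thus $F$ multiplies the flat metric by a positive constant.

If $S=\widehat{\mathbb C}$, then $P$ is finite. It has at least two elements, because the residues sum to zero. By Lemma 3.3, $F$ is an automorphism of $S\setminus P$, and this surface contains $\gamma(\mathbb R)$. It is hyperbolic or a cylinder, and $F$ preserves its Poincaré metric or its flat metric, respectively.

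In each case we pull the metric back by the immersion $\gamma$. This gives a positive, analytic, $T$-periodic density $\ell$ on $\mathbb R$ with
$$
\ell(\eta)|\eta'|\le\ell\qquad\text{or}\qquad \ell(\eta)|\eta'|=\kappa\ell\quad\text{for a constant }\kappa>0 .
$$
Moreover, $\eta(T)=\eta(0)+T$ implies
$$
\int_0^T\ell(\eta)\eta'\,\mathrm dt=\int_0^T\ell\,\mathrm dt .
$$
In the first alternative this forces $\ell(\eta)\eta'=\ell$. In the second, $\eta'$ has no zeros and is therefore positive, and then $\kappa=1$. Hence $H(t)=\int_0^t\ell\big/\int_0^T\ell$ satisfies (3.4). ∎

**Remark 3.1.** In particular, $u$ is nonanalytic if $\frac{\mathrm d}{\mathrm dt}\tau(u(t))\ge1$ at some time. The same holds if the delay vanishes at some time but not identically. The invertibility of $B$ cannot simply be dropped, as the case $B=0$ shows.

## 4. Rational rotation numbers

Theorem 3.1 still allows an iterate of $\eta$ to be a translation. We now exclude this for (1.2). In that situation the delay equation reduces to an overdetermined polynomial system of ordinary differential equations. We examine this system at infinity by means of a valuation, in the spirit of [5].

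For a $\mathbb Q$-subspace $\Gamma\subset\mathbb R$, let $\mathbb H_\Gamma$ be the field of formal series $g=\sum_{\xi\in\Gamma}g_\xi x^\xi$ with complex coefficients and well-ordered support. This field is algebraically closed [14]. The valuation $\nu(g)$ is the least exponent occurring in $g$, and $\nu(0)=\infty$.

**Lemma 4.1.** *Let $y_0,\dots,y_{q-1}$ be positive analytic functions on $\mathbb R$ such that the ring $\mathcal R=\mathbb C[y_0^{\pm1},\dots,y_{q-1}^{\pm1}]$ is closed under differentiation. Let $\mathcal K$ be its field of fractions, and let $G\in\mathcal R$ be nonconstant. Then there are an embedding $\mathcal K\subset\mathbb H_\Gamma$ over $\mathbb C$, an exponent $\mu\in\Gamma$ and an additive map $\alpha:\Gamma\to\mathbb C$ such that:*

1. *$\nu(G)<0$;*
2. *for $0\ne g\in\mathcal K$, the series $Dg=x^{-\mu}g'$ satisfies $\nu(Dg)\ge\nu(g)$, with equality if and only if $\alpha(\nu(g))\ne0$;*
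3. *$\alpha(\nu(y_j))\neq0$ for at least one $j$.*

*Here $g'$ denotes the derivative with respect to $t$.*

*Proof.* We begin with Noether normalization. If the generators satisfy a nontrivial polynomial relation, substitute $y_i=\widetilde y_i\,y_0^{N^i}$ for $i\ge1$. For large $N$, distinct monomials of the relation contain distinct powers of $y_0$. The coefficients of the highest and the lowest power are then units. Hence $y_0$ and $y_0^{-1}$ are integral over $\mathbb C[\widetilde y_1^{\pm1},\dots,\widetilde y_{q-1}^{\pm1}]$.

Repeating this step, we find algebraically independent Laurent monomials $z_1,\dots,z_n$ in the $y_j$ such that $\mathcal R$ is integral over $\mathcal R_0=\mathbb C[z_1^{\pm1},\dots,z_n^{\pm1}]$. As $\mathcal R_0$ is integrally closed, the monic minimal polynomial of $G$ over $\mathbb C(z_1,\dots,z_n)$ has coefficients in $\mathcal R_0$. Since $G\notin\mathbb C$, one of them contains a monomial $z_1^{e_1}\cdots z_n^{e_n}\ne1$.

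Choose rationally independent reals $\beta_i$ with $\sum e_i\beta_i<0$, let $\Gamma$ be their rational span, and map $z_i$ to $x^{\beta_i}$. The coefficient just mentioned has negative valuation. Hence so does some root of the minimal polynomial in $\mathbb H_\Gamma$. We map $G$ to this root and extend the embedding to the algebraic extension $\mathcal K$. This proves (1).

Write $\xi\in\Gamma$ as $\sum\xi_i\beta_i$ with $\xi_i\in\mathbb Q$. The formula $\partial_i\sum g_\xi x^\xi=\sum\xi_ig_\xi x^\xi$ defines a derivation of $\mathbb H_\Gamma$. For $g\in\mathcal K$ we have
$$
g'=\sum_{i=1}^n\frac{z_i'}{z_i}\,\partial_ig .
$$
Indeed, both sides are derivations that agree on $\mathbb C(z_1,\dots,z_n)$, and derivations extend uniquely to algebraic extensions in characteristic zero.

Put $\mu=\min_i\nu(z_i'/z_i)$, let $\alpha_i$ be the coefficient of $x^\mu$ in $z_i'/z_i$, and define $\alpha(\xi)=\sum\alpha_i\xi_i$. If $\xi=\nu(g)$, then $Dg$ equals $\alpha(\xi)g_\xi x^\xi$ plus terms with larger exponents. This proves (2). Finally, $\alpha(\nu(z_i))=\alpha_i\neq0$ for some $i$. Since $z_i$ is a monomial in the $y_j$, assertion (3) follows. ∎

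**Theorem 4.1.** *No nonconstant periodic solution of (1.2) satisfies $\eta^q(t)\equiv t-mT$ with integers $q\ge1$ and $m$.*

*Proof.* Suppose that this identity holds. The positive functions $y_j=\eta'\circ\eta^j$ and $P_j=(\eta^j)'$ are then $q$-periodic in the index $j$, and we take indices modulo $q$. The chain rule and (2.1) give
$$
P_0=1,\qquad P_{j+1}=y_jP_j,\qquad y_j'=aP_j+(b-a)P_{j+1}-bP_{j+2}.
$$
This is a polynomial differential system for $y_0,\dots,y_{q-1}$. These functions are therefore analytic, and $\mathcal R$ is closed under differentiation. The element
$$
G=\frac{y_0'}{y_0}=\frac a{y_0}+(b-a)-by_1\tag{4.1}
$$
is nonconstant. Otherwise the periodic function $y_0=1-u'$ would be a real exponential, and $u$ would be constant.

We apply Lemma 4.1 and put $p_j=x^{-\mu}P_j$. Then
$$
p_{j+1}=y_jp_j,\qquad Dy_j=ap_j+(b-a)p_{j+1}-bp_{j+2}.\tag{4.2}
$$
Let $\nu_0=\min_j\nu(p_j)$.

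*Case 1: $\nu_0>0$.* Call an index $j$ *active* if $\alpha(\nu(y_j))\ne0$. By Lemma 4.1, an active index exists, and every active index satisfies
$$
\nu(y_j)=\nu(Dy_j)\ge\nu_0>0.\tag{4.3}
$$
Put $A_j=\alpha(\nu(p_j))$, so that $A_{j+1}=A_j+\alpha(\nu(y_j))$. If $j$ is not active, then $A_{j+1}=A_j$. If $j$ is active, then
$$
\frac{Dy_j}{y_j}=a\frac{p_j}{y_j}+(b-a)p_j-bp_jy_{j+1}
$$
has valuation zero, while the middle term has positive valuation.

The two outer terms have different valuations. Otherwise $\nu(y_{j+1})=-\nu(y_j)<0$ and $j+1$ would be active, contrary to (4.3). Hence one of them has valuation zero.

- If it is the first, then $\nu(p_j)=\nu(y_j)$, and so $A_{j+1}=2A_j\ne0$.
- If it is the last, then $\nu(y_{j+1})=-\nu(p_j)<0$. By (4.3), the index $j+1$ is not active. This gives $A_j=0$ and therefore $A_{j+1}\ne0$.

Thus $|A_{j+1}|\ge|A_j|$ for all $j$, with strict inequality at active indices. This contradicts $A_q=A_0$.

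*Case 2: $\nu_0\le0$.* Let $c_j$ be the coefficient of $x^{\nu_0}$ in $p_j$. Not all $c_j$ vanish. If $c_j\ne0$, then $\nu(y_j)\ge0$, and Lemma 4.1(2) together with $\alpha(0)=0$ gives $\nu(Dy_j)>0$. Comparing coefficients in (4.2), we find
$$
ac_j+(b-a)c_{j+1}-bc_{j+2}=0\qquad\text{whenever }c_j\neq0 .
$$
Since $a\neq0$, a nonzero $c_j$ cannot be followed by two zeros. By periodicity, no two consecutive $c_j$ vanish.

Now $p_0G=Dy_0/y_0$ has nonnegative valuation and $\nu(G)<0$. Hence $\nu(p_0)>0$, so that $c_0=0$ and $c_1\ne0$. It follows that $\nu(y_0)<0$ and $\nu(y_1)\ge0$. But then (4.1) yields $\nu(G)\ge0$, a contradiction. ∎

Together with Theorem 3.1, this characterizes the analytic periodic solutions.

**Theorem 4.2.** *A nonconstant periodic solution of (1.2) is analytic on $\mathbb R$ if and only if (3.4) holds with an analytic diffeomorphism $H$ and an irrational number $\rho$. In particular, every such solution with rational rotation number is nonanalytic.*

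*Proof.* If $u$ is analytic, then (3.4) holds, and $\rho$ is the rotation number. The equality $\rho=m/q$ would give $\eta^q(t)\equiv t-mT$, which Theorem 4.1 excludes. Conversely, (3.4) shows that $\eta$ is analytic, and hence so is $u(t)=t-1-\eta(t)$. ∎

## 5. The singular set

In this section, $u$ is a nonconstant periodic solution of (1.2). We first carry over to state-dependent delay the result of [16] on attracting periodic points. As in [11], the local extension is obtained as a fixed point of the variation-of-constants formula.

**Lemma 5.1.** *An attracting periodic point does not belong to $\mathcal N$.*

*Proof.* Let $t_0$ be such a point and $t_j=\eta^j(t_0)$, so that $t_q=t_0-mT$. Choose $\kappa>0$ with $\prod_{j=0}^{q-1}(\eta'(t_j)+\kappa)\le1$. For $r>0$ and $0\le j<q$, let $D_j$ be the closed complex disc with center $t_j$ and radius $r\prod_{i<j}(\eta'(t_i)+\kappa)$.

Let $\mathcal B$ consist of the tuples $V=(V_0,\dots,V_{q-1})$ with the following properties. Each $V_j$ is continuous on $D_j$, holomorphic inside and real on the real diameter. Moreover, $V_j(t_j)=u(t_j)$, and $V_j(z)-u'(t_j)z$ is Lipschitz continuous with constant $\kappa$. This set is nonempty and complete in the supremum norm.

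Put $D_q=D_0-mT$ and $V_q=V_0(\cdot+mT)$. For $V\in\mathcal B$ and $z\in D_j$,
$$
|z-1-V_j(z)-t_{j+1}|\le(\eta'(t_j)+\kappa)|z-t_j| .
$$
The delayed argument therefore lies in $D_{j+1}$, and we can define
$$
\mathcal G(V)_j(z)=\mathrm e^{-a(z-t_j)}u(t_j)-b\int_{t_j}^z\mathrm e^{-a(z-\zeta)}V_{j+1}\big(\zeta-1-V_j(\zeta)\big)\,\mathrm d\zeta .
$$
The derivative of this function is $u'(t_j)+O(r)$, uniformly on $\mathcal B$. Hence $\mathcal G$ maps $\mathcal B$ into itself for small $r$.

Let $\Lambda=\|u'\|_\infty+\kappa$. Separating the change of the function from the change of its argument, we obtain
$$
\big|V_{j+1}(\zeta-1-V_j(\zeta))-\widetilde V_{j+1}(\zeta-1-\widetilde V_j(\zeta))\big|\le(1+\Lambda)\|V-\widetilde V\|_\infty .
$$
Thus $\mathcal G$ is a contraction for small $r$ and has a fixed point $V$.

The same estimates hold for real functions on the real diameters, without the requirement of holomorphy. For small $r$, the restrictions of both $u$ and $V$ are fixed points in that class. They coincide, so $u$ is analytic near $t_0$. ∎

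The second part of the next theorem uses a category argument familiar from the theory of circle maps [2].

**Theorem 5.1.**

1. *If $\rho$ is rational and all periodic points are hyperbolic, then $\mathcal N$ is nonempty, is finite modulo $T$, and consists of repelling periodic points.*
2. *There is a dense $G_\delta$ set $\mathcal I\subset\mathbb R$ of irrational numbers, independent of $a$ and $b$, such that $\rho\in\mathcal I$ implies $\mathcal N=\mathbb R$.*

*Proof.* (1) The periodic points are simple zeros of a periodic function, so they are finite in number modulo $T$. Theorem 4.2 gives $\mathcal N\ne\emptyset$. Let $t\in\mathcal N$. By Lemma 2.1 and (R2), the points $\eta^{nq}(t)+nmT$ lie in $\mathcal N$ and converge to a periodic point $t_*\in\mathcal N$. This point is repelling by Lemma 5.1. An orbit of an injective map converges to a repelling fixed point only if it is constant, and so $t=t_*$.

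(2) Let $\mathcal A_n$ be the set of all $(a,b,T,v)$ such that $v$ is smooth and $1$-periodic, $v(t/T)$ solves (1.2), and
$$
|a|,|b|,T\in[1/n,n],\qquad \max v-\min v\ge1/n,\qquad \|v^{(j)}\|_\infty\le n^{j+1}j!\quad(j\ge0).
$$
The union of these sets describes exactly the nonconstant analytic periodic solutions. By the Arzelà–Ascoli theorem, $\mathcal A_n$ is compact in $\mathbb R^3\times C^1$. By (R1) and Theorem 4.2, its rotation numbers form a compact set without rational points. Such a set is nowhere dense.

Let $\mathcal I$ consist of the irrational numbers outside all these sets. It is a dense $G_\delta$ set by Baire's theorem. If $\rho\in\mathcal I$, then $\mathcal N$ is nonempty, closed and invariant under $\eta$. Hence $\mathcal N=\mathbb R$ by (R3). ∎

## 6. Periodic solutions of small amplitude

It remains to show that the situations described above occur. We write (1.2) as
$$
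\varepsilon u'(t)=-u(t)-ku\big(t-1-u(t)\big),\qquad\varepsilon>0,\quad k>1.\tag{6.1}
$$
All function spaces below consist of real $2\pi$-periodic functions, and $\langle\cdot\rangle$ denotes the mean value. For a given $\Omega_0\in(\pi/2,\pi)$, we put
$$
c=\cos\Omega_0,\qquad s=\sin\Omega_0,\qquad\lambda=\mathrm e^{-\mathrm i\Omega_0},\qquad\sigma Z=Z(\cdot-\Omega_0).
$$

### 6.1. Nonanalytic solutions on the Hopf branch

Fix $k>1$ and choose $\Omega_0$ with $c=-1/k$. The substitution $u(t)=(\delta/\Omega)Z(\Omega t)$, $\kappa=\varepsilon\Omega$, turns (6.1) into
$$
\kappa Z'+Z+k\,Z\circ\eta_\delta=0,\qquad\eta_\delta(\theta)=\theta-\Omega-\delta Z(\theta).\tag{6.2}
$$
Here $\eta_\delta$ is the lag map in the variable $\theta=\Omega t$. We normalize the coefficient of $\mathrm e^{\mathrm i\theta}$ in $Z$ to be $1$. For $\delta=0$, a solution is given by $Z_0=2\cos\theta$, $\kappa_0=ks$ and $\Omega_0$.

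Hopf bifurcation with state-dependent delay is well known; see [21]. We include a short argument for the regularity that we need.

**Lemma 6.1.** *For small $|\delta|$, equation (6.2) has a locally unique normalized solution $(Z,\kappa,\Omega)$ near $(Z_0,\kappa_0,\Omega_0)$. As a function of $\delta$, it is of class $C^1$ with values in $C^3\times\mathbb R^2$ and of class $C^2$ with values in $C^1\times\mathbb R^2$.*

*Proof.* For each $j\ge0$, the left-hand side of (6.2) is a continuously differentiable map $C^{j+1}\times\mathbb R^3\to C^j$. Let $X_j$ be the space of triples $(\xi,\dot\kappa,\dot\Omega)\in C^j\times\mathbb R^2$ in which $\xi$ has no first harmonic. At $\delta=0$, the derivative with respect to $(Z,\kappa,\Omega)$ is
$$
(\xi,\dot\kappa,\dot\Omega)\mapsto\mathcal L\xi+\dot\kappa Z_0'-k\dot\Omega\,\sigma Z_0',\qquad\mathcal L\xi=\kappa_0\xi'+\xi+k\sigma\xi .
$$
The operator $\mathcal L:C^{j+1}\to C^j$ is a compact perturbation of an isomorphism. Its symbol $\mathrm in\kappa_0+1+k\lambda^n$ vanishes only for $n=\pm1$, because $1+\kappa_0^2=k^2$. The two parameter directions have first Fourier coefficients $\mathrm i$ and $-\mathrm ik\lambda$, which are independent over $\mathbb R$. The derivative is therefore an isomorphism $X_{j+1}\to C^j$. The implicit function theorem with $j=2$ gives the $C^1$ branch.

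Let $L_\delta$ denote the corresponding derivative along the branch. It is continuous in $\delta$ and invertible as a map $X_{j+1}\to C^j$ for $j=0,1$. As a map $X_2\to C^0$, it is of class $C^1$ in $\delta$. The identity
$$
L_{\delta'}^{-1}-L_\delta^{-1}=-L_{\delta'}^{-1}(L_{\delta'}-L_\delta)L_\delta^{-1}
$$
shows that $L_\delta^{-1}:C^1\to X_1$ is of class $C^1$ in $\delta$. The derivative of the branch equals $kL_\delta^{-1}\big(Z\cdot(Z'\circ\eta_\delta)\big)$, and the argument of $L_\delta^{-1}$ is of class $C^1$ in $\delta$ with values in $C^1$. This proves the last assertion. ∎

For $\delta>0$, we denote the corresponding solution of (6.1) by $u_\delta$ and its rotation number by $\rho(\delta)$. Along the branch, $k$ is fixed and $\varepsilon=\kappa/\Omega$ varies. The next lemma shows that the lag map moves monotonically in suitable coordinates.

**Lemma 6.2.** *There are $\delta_0>0$ and circle diffeomorphisms $h_\delta$ such that $g_\delta=h_\delta^{-1}\circ\eta_\delta\circ h_\delta$ is of class $C^2$ in $(\delta,\theta)$ and satisfies $\partial_\delta g_\delta<0$ for $0<\delta<\delta_0$. Moreover,*
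$$
2\pi\rho(\delta)=\Omega_0+\chi\delta^2+o(\delta^2),\qquad\chi=\frac{c(4c-7)(1+c)}{2s(1-c)(5+4c)}>0.\tag{6.3}
$$

*Proof.* Write $Z=Z_0+\delta Z_1+\delta^2Z_2+o(\delta^2)$, and expand $\kappa$ and $\Omega$ likewise. The terms of order $\delta$ in (6.2) give
$$
\mathcal LZ_1+\kappa_1Z_0'-k\Omega_1\sigma Z_0'=kZ_0\,\sigma Z_0'=k\big(2s+2\operatorname{Re}(\mathrm i\lambda\mathrm e^{2\mathrm i\theta})\big).
$$
The symbol of $\mathcal L$ equals $k(1-c)$ at $n=0$ and $-k(1-c)(1+2\lambda)$ at $n=2$. Hence $\kappa_1=\Omega_1=0$ and
$$
Z_1=z_0+2\operatorname{Re}(z_2\mathrm e^{2\mathrm i\theta}),\qquad z_0=\frac{2s}{1-c},\qquad z_2=\frac{-\mathrm i\lambda}{(1-c)(1+2\lambda)} .
$$
The terms of order $\delta^2$ give
$$
\mathcal LZ_2+\kappa_2Z_0'=k\Big((\Omega_2+Z_1)\sigma Z_0'+Z_0\,\sigma Z_1'-\tfrac12Z_0^2\,\sigma Z_0''\Big).
$$
Comparing the coefficients of $\mathrm e^{\mathrm i\theta}$, we find
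$$
\frac{\mathrm i\kappa_2}k=\mathrm i\lambda(\Omega_2+z_0)+\frac{2\lambda^3-1}{(1-c)(1+2\lambda)}+\lambda+\frac{\bar\lambda}2 .
$$
The real part of this equation is
$$
s(\Omega_2+z_0)=\frac{5+8c-8c^2-8c^3}{(1-c)(5+4c)}-\frac{3c}2 .\tag{6.4}
$$

We seek $h_\delta(\theta)=\theta+\delta v_1(\theta)+\delta^2v_2(\theta)$ such that $g_\delta(\theta)=\theta-\Omega_0-\chi\delta^2+o(\delta^2)$. This amounts to
$$
v_1-\sigma v_1=Z_0,\qquad v_2-\sigma v_2=Z_0'v_1+\Omega_2+Z_1-\chi .
$$
The first equation is solved by $v_1=2\operatorname{Re}\big(\mathrm e^{\mathrm i\theta}/(1-\lambda)\big)$, for which $\langle Z_0'v_1\rangle=-s/(1-c)$. The right-hand side of the second contains only the harmonics $0$ and $\pm2$. Since $\lambda^2\ne1$, it has a trigonometric polynomial as a solution when
$$
\chi=\Omega_2+z_0-\frac s{1-c}.
$$
Inserting (6.4) and $s^2=(1-c)(1+c)$ gives the value in (6.3). It is positive because $-1<c<0$.

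The expansion of $g_\delta$ is uniform in $\theta$ and implies that of $\rho(\delta)$. By Lemma 6.1, $g_\delta(\theta)$ is of class $C^2$. Therefore $\partial_\delta g_\delta=-2\chi\delta+o(\delta)$ uniformly in $\theta$. ∎

We are now able to answer the question raised in the introduction.

**Theorem 6.1.** *For every $k>1$ there is $\delta_0>0$ such that the smooth periodic solutions $u_\delta$ of (6.1) have the following properties.*

1. *For all $\delta$ in an open and dense subset of $(0,\delta_0)$, the solution $u_\delta$ is nonanalytic and has finitely many singular points per period.*
2. *Every interval $(0,\delta_1)\subset(0,\delta_0)$ contains uncountably many $\delta$ for which $u_\delta$ is nowhere analytic.*

*Proof.* (1) Let $\mathcal O$ be the set of $\delta$ for which $\rho(\delta)$ is rational and all periodic points are hyperbolic. This set is open, since having zeros, all of them simple, is a property of periodic functions that persists under $C^1$ perturbations. By Theorem 5.1(1), it suffices to prove that $\mathcal O$ is dense.

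Let $I\subset(0,\delta_0)$ be an open interval. By Lemma 6.2 and (R1), it contains a point $\delta_*$ with rational rotation number $m/q$. Put
$$
E(\delta,\theta)=g_\delta^q(\theta)-\theta+2\pi m .
$$
The chain rule gives $\partial_\delta E<0$. The function $E(\delta_*,\cdot)$ has a zero, and by Theorem 4.1 it does not vanish identically. If it has a positive value, then $E(\delta,\cdot)$ changes sign for all $\delta$ slightly larger than $\delta_*$. If it has a negative value, the same holds for all slightly smaller $\delta$. Thus $\rho=m/q$ on an open interval $I'\subset I$.

The zero set of $E$ is covered by countably many $C^1$ graphs $\delta=\Delta(\theta)$. A periodic point is nonhyperbolic exactly when $\Delta'(\theta)=0$. By Sard's theorem, the corresponding values of $\delta$ form a null set. Hence $I'$ meets $\mathcal O$.

(2) By (6.3) and continuity, $\rho((0,\delta_1))$ contains an open interval. This interval contains uncountably many points of $\mathcal I$, and Theorem 5.1(2) applies. ∎

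### 6.2. Analytic solutions

Finally, we show that the case allowed by Theorem 4.2 occurs. Following the idea of [9], we treat the conjugacy as the unknown. A number $\rho$ is *badly approximable* if $\inf_{n\ne0}|n|\,|1-\mathrm e^{2\pi\mathrm in\rho}|>0$. For such numbers the small divisors cost one derivative, which the differential equation returns.

**Theorem 6.2.** *For every badly approximable $\rho\in(1/4,1/2)$, there are analytic periodic solutions of (6.1), for suitable $\varepsilon>0$ and $k>1$, with rotation number $\rho$ and arbitrarily small positive amplitude.*

*Proof.* Put $\Omega_0=2\pi\rho$. For $j=0,1$, let $\mathcal W^j$ be the Banach algebra of functions whose Fourier coefficients satisfy $\sum(1+|n|)^j\mathrm e^{|n|}|\psi_n|<\infty$. Its elements are analytic. Let $J$ be the Fourier multiplier with symbol $(\lambda^n-1)^{-1}$ for $n\ne0$ and symbol $0$ for $n=0$. By the hypothesis on $\rho$, it is bounded from $\mathcal W^1$ to $\mathcal W^0$.

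For small $\psi\in\mathcal W^1$ with mean zero, small $\beta\in\mathbb R$, and $(\widetilde a,\widetilde b)$ near $(-c/s,1/s)$, define
$$
\begin{aligned}
Y&=1+\beta+(\widetilde a+\widetilde b\sigma)(1-\sigma)\psi,\\
\mathcal F(\psi,\beta,\widetilde a,\widetilde b)&=\log(1+\psi')-\langle\log(1+\psi')\rangle-J\log Y+\langle\log Y\rangle .
\end{aligned}
$$
The map $\mathcal F$ is analytic with values in $\mathcal W^0$ and vanishes for $(\psi,\beta)=0$. Hence $\delta^{-1}\mathcal F(\delta\psi,\delta\beta,\widetilde a,\widetilde b)$ extends analytically to $\delta=0$, where it equals
$$
\psi'+\widetilde a\psi+\widetilde b\sigma\psi+\beta .
$$
This expression vanishes at $\psi=2\cos\theta$, $\beta=0$, $\widetilde a=-c/s$, $\widetilde b=1/s$.

We fix the first harmonic of $\psi$ and differentiate with respect to the remaining unknowns. The parameter $\beta$ accounts for the mean value. The parameters $\widetilde a$ and $\widetilde b$ account for the first harmonic, since $1$ and $\lambda$ are independent over $\mathbb R$. For $|n|\ge2$, the symbol $\mathrm in+\widetilde a+\widetilde b\lambda^n$ is nonzero because $\widetilde b^2=1+\widetilde a^2$, and its modulus grows like $|n|$. The derivative is thus an isomorphism, and the implicit function theorem yields zeros of $\mathcal F$ with $\psi\ne0$ and $(\psi,\beta)$ arbitrarily small.

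At such a zero, taking the mean gives $\langle\log Y\rangle=0$. Applying $\sigma-1$ then gives $\sigma\phi'=Y\phi'$, where $\phi(\theta)=\theta+\psi(\theta)$ is an analytic diffeomorphism. Put
$$
X=(1-\sigma)\psi+\frac\beta{\widetilde a+\widetilde b},\qquad r=\Omega_0-\frac\beta{\widetilde a+\widetilde b}>0 .
$$
Then $Y=1+\widetilde aX+\widetilde b\sigma X$, and
$$
\sigma\phi=\phi-r-X,\qquad X'=\phi'-\sigma\phi'=-(\widetilde aX+\widetilde b\sigma X)\phi' .
$$
Consequently, $u(\phi(\theta)/r)=X(\theta)/r$ defines a nonconstant analytic solution of (1.2) with $a=r\widetilde a$, $b=r\widetilde b$ and period $2\pi/r$. Its lag map is conjugate to $\theta\mapsto\theta-\Omega_0$, so its rotation number is $\rho$. Since $b>a>0$, it solves (6.1) with $\varepsilon=1/a$ and $k=b/a$. ∎

**Remark 6.1.** We have not determined the Lebesgue measure of the set of amplitudes for which $u_\delta$ is analytic. Also, the proof of Theorem 4.1 uses $a\neq0$, so for $a=0$ we obtain only the conclusion of Theorem 3.1.
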